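# Synchronization, coalescence and roughness in every dimension: the stochastic heat equation at strong disorder and first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the directed polymer of the semidiscrete stochastic heat equation is replica symmetric in every dimension and at every temperature. Whenever the quenched free energy is below the annealed one, we deduce four consequences: the polymer localizes along a single path, solutions forget bounded perturbations of the initial height, the height has unbounded fluctuations, and stationary global solutions have the Liouville property. The same mechanism works at zero temperature. For first-passage percolation on $\mathbb Z^d$, $d\ge2$, with any absolutely continuous weights, we prove that fluctuations diverge, that geodesics with nearby endpoints coalesce, and that the Benjamini–Kalai–Schramm midpoint problem has a positive answer.

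## 1. Results

### 1.1 The stochastic heat equation

Let $(W^x)_{x\in\mathbb Z^d}$ be independent two-sided Brownian motions, and let $\Delta$ generate the rate-one simple random walk $X$. For $\beta>0$ and $f>0$, let $u_f$ solve the Itô equation
$$du(x,t)=\Delta u(x,t)\,dt+\beta u(x,t)\,dW^x_t,\qquad u(\cdot,0)=f .$$
We write $|x|$ for the $\ell^1$ norm. We say that $f$ has *slope* $b\in\mathbb R^d$ if $\log f(x)=b\cdot x+o(|x|)$.

Bakhtin and Khanin [BK] conjectured that such equations have a unique stationary global solution of each slope, in every dimension. The expected mechanism is that solutions forget their initial data. Results of this kind are known for several models with $d=1$, using planarity [BCK, BL, JR]. Hurth, Khanin and Navarro Lameda [HKN] treat the equation above for $d\ge3$, small $\beta$ and $b=0$, using a factorization of partition functions. In discrete time, factorization on the diffusive scale is now known throughout weak disorder [JL]. Neither method applies at strong disorder when $d\geq2$.

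Fix $L\ge1$ and put $B^x_s=W^x_L-W^x_{L-s}$. For an interval $I\subset[0,L)$ let $H_I(X)=\int_I dB_s^{X_s}$, and let $H=H_{[0,L)}$. The Feynman–Kac formula [CM] reads
$$u_f(y,L)=e^{-\beta^2L/2}E_y[e^{\beta H(X)}f(X_L)].$$
Let $P$ be the law of the walk started uniformly in a fixed finite set $\Lambda$. The polymer measure is
$$\mu(d\gamma)=\mathcal Z^{-1}e^{\beta H(\gamma)}f(\gamma_L)\,P(d\gamma),$$
where $\mathcal Z$ normalizes it. Given $B$, let $\gamma,\gamma'$ be independent samples from $\mu$. The symbols $\mathbb P,\mathbb E$ refer to the noise and the samples together. The overlaps are
$$R_I=\frac1{|I|}\int_I\mathbf 1\{\gamma_s=\gamma'_s\}\,ds,\qquad R=R_{[0,L)} .$$

**Theorem 1 (replica symmetry).** *Let $d\ge1$, $\beta>0$ and $A>0$. As $L\to\infty$, uniformly over $f$ with $|\log f(x)|\le A(L+|x|)$,*
$$\mathbb E\Big[\Big(R-1+\frac{H(\gamma)}{\beta L}\Big)^2\Big]\to0\qquad\text{and}\qquad \mathbb E\operatorname{Var}(R\mid B)\to0 .$$

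The analogous statement is false on a tree at low temperature [DS].

Let $E^b$ refer to the walk from $0$ that jumps by each unit vector $e$ at rate $e^{b\cdot e}/2d$. Define
$$\lambda(\beta,b)=\lim_{L\to\infty}L^{-1}\,\mathbb E\log E^b[e^{\beta H(X)-\beta^2L/2}]\le0 .$$
The limit exists by superadditivity. The condition $\lambda<0$ is called (very) strong disorder. For $b=0$ it holds for all $\beta>0$ when $d\le2$ [Be], and for all large $\beta$ in every dimension [CM].

A *global solution* is a function $v\ge0$ on $\mathbb Z^d\times\mathbb R$ such that $v(\cdot,t)$ is obtained from $v(\cdot,s)$ by the Feynman–Kac formula whenever $s<t$. A *stationary solution of slope $b$* is a random positive global solution $Z$, possibly on a larger probability space, whose profile $Z(\cdot,s)/Z(0,s)$ has slope $b$, is independent of the noise increments after $s$, and has a law not depending on $s$.

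**Theorem 2.** *Let $d\ge1$ and $\lambda=\lambda(\beta,b)<0$. Let $f$ have slope $b$, and let $L\to\infty$.*

*(a) (Localization.) For each $\zeta>0$, $\mathbb P(R\ge2|\lambda|/\beta^2-\zeta)\to1$. If $\lambda(\cdot,b)$ is differentiable at $\beta$, then $R\to-\beta^{-1}\partial_\beta\lambda$ in probability.*

*(b) (Synchronization.) For all $y$ and $K\ge1$,*
$$\sup_{g:\ K^{-1}\le g/f\le K}\left|\frac{u_g(y,L)}{u_g(0,L)}-\frac{u_f(y,L)}{u_f(0,L)}\right|\to0\quad\text{in probability.}$$

*(c) (Roughness.) $\sup_s\mathbb P(s<\log u_f(0,L)<s+1)\to0$. In particular, $\operatorname{Var}\log u_f(0,L)\to\infty$.*

*(d) (Liouville property.) Let $Z$ be a stationary solution of slope $b$. Almost surely, every global solution $v$ with $v/Z$ bounded is a constant multiple of $Z$.*

Earlier localization results give positive mean overlap [CC, Ch1], or localization along a bounded number of paths [BC1, Ba]. Bates and Chatterjee [BC1] ask when one path suffices and when the overlap concentrates. Part (a) answers both questions for this model. I know of no earlier version of (b), (c) or (d) at strong disorder with $d\ge2$.

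### 1.2 First-passage percolation

Give the edges of $\mathbb Z^d$ i.i.d. nonnegative weights with an absolutely continuous law. No moment condition is imposed. Let $T(y,y')$ be the passage time and $\gamma(y,y')$ the almost surely unique geodesic.

**Theorem 3.** *Let $d\ge2$.*

*(a) (Divergence of fluctuations.) $\sup_s\mathbb P(s\le T(0,y)\le s+1)\to0$ as $|y|\to\infty$. In particular, $\operatorname{Var}T(0,y)\to\infty$.*

*(b) (Coalescence.) Fix $x,x'\in\mathbb Z^d$. The number of edges in $\gamma(y,y')\,\triangle\,\gamma(y+x,y'+x')$ is tight over all $y,y'\in\mathbb Z^d$.*

*(c) (Midpoint problem.) $\mathbb P(0\in\gamma(y,y'))\to0$ as $\min(|y|,|y'|)\to\infty$.*

For $d=2$, fluctuations were known to diverge [NP, BC2, DHHX]. For $d\ge3$ the best variance lower bound was Kesten's constant [K2]; see [DHHX]. The non-random fluctuation was known to diverge [Na].

The midpoint problem was posed in [BKS] and solved in the plane in [AH], after [DH]; see also [DEP1]. For $d\ge3$, Alexander [Al] treated it under unproved curvature and fluctuation hypotheses. Dembin, Elboim and Peled [DEP2] bounded the number of exceptional edges and stated (c) as open. All three parts are new for $d\ge3$.

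**What is not proved.** The full Bakhtin–Khanin conjecture remains open. Theorem 2(b) covers bounded perturbations of $\log f$, not all sublinear ones, and we do not construct stationary solutions. We give no rates of convergence.

### 1.3 The idea

On a tree the polymer has rivals: paths that avoid it for a macroscopic time and have almost the same energy. Beating them biases the environment along the polymer. We show that this bias vanishes on $\mathbb Z^d$.

A stretch of length $2^k$ has only $2^{O(k)}$ possible endpoints. For this reason a fixed bias can persist only through a change of $O(k)$ in the energy of the stretch. On the other hand, we can transfer energy between two nearby stretches. A long detour that avoids both does not notice the transfer. Only detours of length $2^k$, up to powers of $k$, resist it. If these have density $\alpha_k$, we can transfer about $1/\alpha_k$. A bias therefore forces $\alpha_k\gtrsim1/k$ at every large scale. This is impossible, because the $\alpha_k$ are summable over separated scales while the numbers $1/k$ need not be.

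Several ingredients are familiar: path switching, Gaussian integration by parts for overlaps [CC], lattice-animal counting [CGGK], and the use of nearly undetectable perturbations to bound fluctuations from below [Ch2, DEP2].

## 2. Choosing a scale

For an integer $k\geq2$ put
$$n=2^k,\qquad \ell=n/k^4,\qquad \mathcal R_k=[n/k^7,\;nk^7].$$

**Lemma 4.** *For each $\eta\in(0,1)$ there is a finite set $\mathcal K$ of integers $k\ge1/\eta$, with the ranges $\mathcal R_k$ pairwise disjoint, such that the following holds. If $\sum_{k\in\mathcal K}\alpha_k\le C$, then $\alpha_k\le C\eta/k$ for some $k\in\mathcal K$.*

*Proof.* Let $k_j=\lfloor20j\log_2j\rfloor$. For large $j$ we have $k_{j+1}-k_j>7\log_2(k_jk_{j+1})$, so the ranges are disjoint. Since $\sum1/k_j=\infty$, we can choose finitely many large $k_j$ whose reciprocals sum to at least $1/\eta$. ∎

Below we fix a sufficiently small $\eta$ and then let $L\to\infty$. Constants $C$ do not depend on $\eta$, $k$ or $L$. Since $\mathcal K$ is finite, terms $o(1)$ are uniform over $k\in\mathcal K$.

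## 3. Proof of Theorem 1

In this section constants may depend on $d,\beta,A,\Lambda$. Time intervals are half-open and paths are right-continuous.

Given $B$ and the path outside the interior of an interval $J$, the polymer on $J$ is a *bridge*: the random walk bridge between its two endpoints, weighted by $e^{\beta H_J}$.

The *contact set* $\mathcal C(\gamma,\gamma')=\{s<L:\gamma_s=\gamma'_s\}$ is a finite union of half-open intervals. The components of its complement in $[0,L)$ are *gaps*. Suppose two independent polymers or bridges in the same noise are in contact at two given times. Exchanging their pieces between these times preserves both their joint law and their contact set.

The number $N$ of jumps of $\gamma$ satisfies
$$\mathbb EN\le CL. \tag{1}$$
Indeed, Jensen's inequality gives $\mu(N)\le\log E[e^{N+\beta H}f(X_L)]-\log\mathcal Z$. The first term has mean at most $\beta^2L/2+\log E[e^Nf(X_L)]\le CL$. Also $\mathbb E\log\mathcal Z\ge E\log f(X_L)\ge-CL$.

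### Step 1. Integration by parts along the path

For an interval $I$ define
$$h_I=\beta H_I(\gamma),\qquad \varepsilon_I=1-\frac{h_I}{\beta^2|I|},\qquad \rho_I=\mathbb E[R_I\mid B,\gamma].$$
Fix finitely many disjoint intervals $I$. Given $\gamma$, define $B^\perp$ by
$$B^x_t=B^{\perp,x}_t+\sum_I\frac{h_I}{\beta|I|}\,\big|\{s\in I:s\le t,\ \gamma_s=x\}\big| .$$
For a fixed path and Brownian noise, the $h_I$ are independent $N(0,\beta^2|I|)$ variables, independent of $B^\perp$. So under $\mathbb P$, given $(\gamma,B^\perp)$, their density is proportional to
$$\mathcal Z^{-1}\prod_I\exp\big(h_I-h_I^2/(2\beta^2|I|)\big).$$

Let $\partial_I$ be the derivative in $h_I$ with the other coordinates fixed. Then $\partial_I\beta H(\gamma')=R_I$, and hence $\partial_I\log\mathcal Z=\rho_I$. The density has logarithmic derivative $\varepsilon_I-\rho_I$ and Gaussian tails. Therefore
$$\mathbb E[\partial_IF]=\mathbb E[F(\rho_I-\varepsilon_I)] \tag{2}$$
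whenever $F$ is Lipschitz in $h_I$ and both sides are integrable. In particular $\mathbb E(\rho_I-\varepsilon_I)=0$.

Both $\mathcal Z$ and $e^{h_I}/\mathcal Z$ are nondecreasing in $h_I$. Hence $h_I$ lies stochastically between $N(0,\beta^2|I|)$ and $N(\beta^2|I|,\beta^2|I|)$. It follows that
$$\mathbb E\operatorname{dist}(\varepsilon_I,[0,1])^2\le1/(\beta^2|I|). \tag{3}$$

The bias described in §1.3 is $\rho_I-\varepsilon_I$. We show that it is small.

### Step 2. Overlaps factorize

Let $L\alpha_k$ be the expected total length of the gaps whose lengths lie in $\mathcal R_k$. Then $\sum_{\mathcal K}\alpha_k\le1$. Fix $k\in\mathcal K$ with $\alpha_k\le\eta/k$.

Starting from $0$, tile $[0,L)$ by *windows* $\mathcal W$ of length $kn$, leaving a remainder shorter than $kn$. We assume $L\ge2kn$. Cut each window into $k$ *stretches* $I$ of length $n$. Cut each stretch into $k^4$ *blocks* of length $\ell$.

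Fix a window $\mathcal W$ and put
$$\mathcal A=\{\mathcal C(\gamma,\gamma')\cap\mathcal W\ne\emptyset\},\qquad w=\mathbb P(\mathcal A\mid B,\gamma).$$
Let $J\subset\mathcal W$ be a block or a stretch. Obtain $\gamma^*$ from $\gamma$ by resampling the bridge on $J$, independently of $\gamma'$. For $s\in J$ let
$$\rho(s)=\mathbb P(\gamma'_s=\gamma_s\mid B,\gamma),\qquad q^J(s)=\mathbb P(\gamma^*_s=\gamma_s\mid B,\gamma).$$
Call $s$ *regular* for a pair of paths if their contact set either misses $\mathcal W$, or meets all three of $J\cap(-\infty,s)$, $J\cap(s,\infty)$ and $\mathcal W\setminus J$. We claim that
$$\mathbb E|\rho(s)-wq^J(s)|\le2\,\mathbb P\big(s\text{ is irregular for }(\gamma,\gamma')\big). \tag{4}$$

Put $\chi=\mathbf 1\{\gamma'_s=\gamma_s\}-\mathbf 1\{\gamma^*_s=\gamma_s\}$. By conditional independence,
$$\rho(s)-wq^J(s)=\mathbb E[\chi\mathbf 1_{\mathcal A}\mid B,\gamma].$$
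Let $\mathcal A^*$ be the event that $\gamma^*$ and $\gamma'$ are in contact in $J$ both before and after $s$. On $\mathcal A^*$, take the first pair of rational contact times in $J$ that surrounds $s$, in a fixed enumeration of pairs. Exchange the two paths between these times. This preserves the conditional law and the chosen pair, and it reverses the sign of $\chi$. So $\mathbb E[\chi\mathbf 1_{\mathcal A^*}\mid B,\gamma]=0$.

Now suppose $s$ is regular for both $(\gamma,\gamma')$ and $(\gamma^*,\gamma')$. Then each of $\mathcal A,\mathcal A^*$ occurs exactly when $\gamma'$ has a contact in $\mathcal W\setminus J$, where $\gamma=\gamma^*$. The two pairs have the same law, so (4) follows.

We next bound the total length of irregular times, as $J$ runs over all blocks or over all stretches. Apart from finitely many points, there are two kinds.

* The set $\mathcal C\cap\mathcal W$ is nonempty and contained in $J$. This happens for at most one $J$ per window and contributes at most $L|J|/(kn)$.
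* The time $s$ lies in a gap that reaches an end of $J$ but does not contain $\mathcal W$. If the gap is shorter than $n/k^7$, then $s$ is that close to an end of $J$; this contributes at most $2L/k^3$. If the gap is longer than $nk^7$, then $s$ is within $kn$ of an end of the gap; this contributes at most $2L/k^6$. The other gaps contribute at most $L\alpha_k$ in expectation.

For a stretch $I$, let $q_I$ be the average over $s\in I$ of $q^J(s)$, where $J$ is the block containing $s$. Let $\hat\rho_I$ be the average of $q^I(s)$. Write $\operatorname{avg}$ for an average over stretches. Then (4) and $k\geq1/\eta$ give
$$\operatorname{avg}\mathbb E|\rho_I-wq_I|\le C\eta/k,\qquad \operatorname{avg}\mathbb E|\rho_I-w\hat\rho_I|\le C\eta. \tag{5}$$
The factor $w\in[0,1]$ is the same for all stretches in a window.

From now on, use the coordinates of Step 1 for the family of all stretches. Among the variables $h$, the functions $q_I$ and $\hat\rho_I$ depend only on $h_I$. The derivative $\partial_Iq_I$ is a sum over $k^4$ blocks of $(\ell/n)^2$ times the variance of a bridge overlap. Thus
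$$0\le\partial_Iq_I\le k^{-4}. \tag{6}$$

### Step 3. An entropy bound

Set $c=\eta^{1/5}$ and $m=k/c^2$. As a function of $h_I$, the difference $\hat\rho_I-\varepsilon_I$ is continuous and increases strictly from $-\infty$ to $\infty$. Let $h_I^*$ be the point where it equals $c$. This point depends only on $\gamma$ and the increments of $B^\perp$ in $I$. We claim that
$$\operatorname{avg}\mathbb P(h_I\ge h_I^*+m)\le Cc. \tag{7}$$

Let $\pi_I(x,y)$ be the probability of $\{h_I\ge h_I^*+m\}$ under the bridge from $x$ to $y$ on $I$. It is a function of the noise increments in $I$. Apply Step 1 to this bridge alone. The conditional density of $h_I$ then has logarithmic derivative $\varepsilon_I-\hat\rho_I$, which is at most $-c$ on $[h_I^*,\infty)$. Hence $\mathbb E\pi_I(x,y)\le e^{-cm}$. By convexity, $\mathbb Ee^{cm\,\pi_I(x,y)}\le2$.

List the stretches in order as $I_1,\dots,I_M$. Let $\kappa(x)$ be the probability on $\mathbb Z^d$ proportional to $(1+|x|)^{-d-1}$. Define
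$$Y=\sum_{x_0\in\Lambda}\sum_{x_1,\dots,x_M}\prod_{j=1}^M\kappa(x_j-x_{j-1})\,e^{cm\,\pi_{I_j}(x_{j-1},x_j)} .$$
The noise is independent on different stretches, so $\mathbb EY\le|\Lambda|2^M$. Keeping only the term $x_j=\gamma_{jn}$ gives
$$cm\sum_j\pi_{I_j}(\gamma_{(j-1)n},\gamma_{jn})\le\log Y+CM+(d+1)\sum_j\log(1+|\gamma_{jn}-\gamma_{(j-1)n}|).$$
By Jensen's inequality and (1), the right side has mean at most $CMk$. The left side has mean $cm\sum_I\mathbb P(h_I\ge h_I^*+m)$. Since $cm=k/c$, this proves (7).

### Step 4. Transferring energy

Let $I\ne I'$ be stretches in the same window. Drop the subscript $I$, and use primes for $I'$. Write $[x]_0^a=\min(\max(x,0),a)$ and set
$$D=q\varepsilon'-q'\varepsilon,\qquad F=[h-h^*]_0^m-m\,[k^2D]_0^1 .$$
Then $|F|\le m$. Moreover $F\ge0$ when $D\le0$, and $F\le0$ when $D\ge k^{-2}$. So $FD\le m/k^2$ everywhere.

Apply (2) to $q'F$ in the variable $h$ and to $qF$ in the variable $h'$, and subtract:
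$$\mathbb E[q'\partial F-q\,\partial'F]=\mathbb E[F(q'\rho-q\rho')]+\mathbb E[FD].$$
The common factor $w$ cancels in the first term on the right, so
$$|q'\rho-q\rho'|\le|\rho-wq|+|\rho'-wq'|.$$
By (3) and (6), $\mathbb E(|\partial D|+|\partial'D|)\le Ck^{-4}$. Hence the left side equals
$$\mathbb E[q'\mathbf 1\{h^*<h<h^*+m\}]+O(m/k^2).$$
Average over ordered pairs in a common window and use (5). This gives
$$\operatorname{avg}_{I\ne I'}\mathbb E\big[q_{I'}\mathbf 1\{h_I^*<h_I<h_I^*+m\}\big]\le Cm\eta/k=Cc^3. \tag{8}$$

### Step 5. Conclusion

Call $I$ *critical* if $h_I^*<h_I<h_I^*+m$ and $q_I\ge c$. Let $N_{\mathcal W}$ count the critical stretches in $\mathcal W$. By (8), the average over windows of $\mathbb E[N_{\mathcal W}(N_{\mathcal W}-1)]$ is at most $Cc^2k^2$. Therefore
$$\operatorname{avg}\mathbb P(I\text{ critical})\le1/k+Cc .$$

Put $e_I=|\rho_I-wq_I|+|\rho_I-w\hat\rho_I|$, so that $\rho_I\le\min(q_I,\hat\rho_I)+e_I$. If $h_I\le h_I^*$, then $\rho_I-\varepsilon_I\le c+e_I$. If $q_I<c$, then $\rho_I\le c+e_I$. In every case,
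$$(\rho_I-\varepsilon_I)_+\le c+e_I+(\varepsilon_I)_-+\mathbf 1\{I\text{ critical}\}+\mathbf 1\{h_I\ge h_I^*+m\}.$$
Now use (3), (5), (7) and $\mathbb E(\rho_I-\varepsilon_I)=0$. We obtain $\operatorname{avg}\mathbb E|\rho_I-\varepsilon_I|\le Cc$.

Let $\rho,\varepsilon$ now refer to $[0,L)$. They are length-weighted averages of their values on the stretches and the remainder. The remainder contributes $o(1)$ by (3). Since $\eta$ was arbitrary,
$$\mathbb E|\rho-\varepsilon|\to0\quad\text{uniformly in }f. \tag{9}$$
By (3) and $\rho\in[0,1]$, the convergence also holds in $L^2$. Taking $F=\rho-\varepsilon$ in (2) gives
$$\mathbb E(\rho-\varepsilon)^2=\mathbb E\operatorname{Var}(R\mid B,\gamma)+1/(\beta^2L).$$
Thus $\mathbb E(R-\varepsilon)^2\le2\,\mathbb E(\rho-\varepsilon)^2\to0$. Finally, the Efron–Stein inequality for the two samples gives $\mathbb E\operatorname{Var}(R\mid B)\le2\,\mathbb E\operatorname{Var}(R\mid B,\gamma)\to0$. ∎

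## 4. Proof of Theorem 2

**(a)** We prove this for any deterministic family $f=f_L$ with
$$\delta_L:=\sup_x\frac{|\log f_L(x)-b\cdot x|}{L+|x|}\to0. \tag{10}$$
A fixed $f$ of slope $b$ satisfies (10).

The function $\psi(\beta)=\lambda(\beta,b)+\beta^2/2$ is convex. By Gaussian concentration, $L^{-1}\log E^b[e^{\beta'H}]\to\psi(\beta')$ in probability for each $\beta'>0$. Tilting the walk by $e^{b\cdot X_L}$ gives
$$L^{-1}\log E[e^{\beta'H}f_L(X_L)]\to\psi(\beta')+\log E_0e^{b\cdot X_1}\quad\text{in probability.}$$
Here the factor left after tilting lies between $e^{\pm\delta_L(L+|X_L|)}$. It does not affect the limit: apply Hölder's inequality with an exponent close to $1$, in both directions, and use the continuity of $\psi$.

Exponential Chebyshev inequalities now show that the distance from $H(\gamma)/L$ to $[\psi'(\beta-),\psi'(\beta+)]$ tends to $0$ in probability. By Theorem 1, so does the distance from $R$ to
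$$[-\lambda'(\beta+)/\beta,\ -\lambda'(\beta-)/\beta].$$

It remains to prove $\lambda'(\beta+)\le2\lambda/\beta$. By Brownian scaling, $\psi(\beta)/\beta^2$ is the free energy at coupling $1$ of the tilted walk run at speed $\beta^{-2}$. This free energy is nondecreasing in the speed, as in [Ju]. Indeed, a faster walk is a sum $X+X'$ of independent walks. Apply Jensen's inequality in $X'$, and note that the noise shifted along a fixed path $X'$ has its original law. Thus $\lambda/\beta^2$ is nonincreasing in $\beta$, which gives the claim.

**(b)** Let $\theta_L=\mathbb P(\mathcal C(\gamma,\gamma')=\emptyset\mid B)$. By (a), $\theta_L\to0$ in probability. For every $\varphi:\mathbb Z^d\to[0,K]$,
$$\big|\operatorname{Cov}_\mu\big(\mathbf 1\{\gamma_0=y\},\varphi(\gamma_L)\big)\big|\le K\theta_L. \tag{11}$$
To see this, write the covariance as half the mean of
$$\big(\mathbf 1\{\gamma_0=y\}-\mathbf 1\{\gamma'_0=y\}\big)\big(\varphi(\gamma_L)-\varphi(\gamma'_L)\big).$$
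On $\{\mathcal C\neq\emptyset\}$, exchange the paths after the first rational contact time in a fixed enumeration. This preserves the law and reverses the sign, which proves (11).

Take $y\neq0$, $\Lambda=\{0,y\}$ and $\varphi=g/f$. Since $\mu(\varphi(\gamma_L))\ge1/K$, we get, for all admissible $g$ at once,
$$\left|\frac{u_g(y,L)}{u_g(0,L)+u_g(y,L)}-\frac{u_f(y,L)}{u_f(0,L)+u_f(y,L)}\right|\le K^2\theta_L .$$

It remains to show that the ratios of $u_f$ at neighbouring sites are tight. Let
$$J(t)=\frac1{2d}\sum_{|e|=1}\mathbb E\frac{u_f(x+e,t)}{u_f(x,t)} .$$
Itô's formula gives $\frac d{dt}\mathbb E\log u_f(x,t)=J(t)-1-\beta^2/2$ for almost every $t$. By scaling, $u_f(x,t)$ has the law of
$$e^{-\beta^2t/2}E_x\big[t^{N}e^{1-t}e^{\beta\sqrt tH_{[0,1)}}f(X_1)\big],$$
where $N$ counts jumps. Differentiating and comparing gives $J(t)=\mathbb EN/t+\beta\,\mathbb EH(\gamma)/(2t)$, where $N$ and $H(\gamma)$ now refer to the polymer of length $t$ from $x$. We have $\mathbb EH(\gamma)\le\beta t$, because $\mathbb E\varepsilon=\mathbb E\rho\ge0$. With (1), this bounds $J(t)$ for almost every $t\ge1$. Fatou's lemma extends the bound to every $t\geq 1$.

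**(c)** Take $\Lambda=\{0\}$, $I=[0,L)$ and $F=[\log\mathcal Z-s]_0^1$ in (2). Then
$$\mathbb E[\rho\,\mathbf 1\{s<\log\mathcal Z<s+1\}]\le\mathbb E|\rho-\varepsilon| .$$
The right side tends to $0$ by (9). By (a), $\rho\ge|\lambda|/\beta^2$ with probability tending to one. Since $\log\mathcal Z=\log u_f(0,L)+\beta^2L/2$, this proves (c).

**(d)** Fix an integer $t$ and $y\ne0$. Run the polymer backwards from time $t$, with $\Lambda=\{0,y\}$ and $f_L=Z(\cdot,t-L)/Z(0,t-L)$. This function is independent of the noise in $[t-L,t]$. By stationarity it satisfies (10) in probability. Conditioning on $f_L$, we get $\theta_L\to0$ in probability, and hence almost surely along a subsequence.

Let $v\le KZ$ be any global solution. Apply (11) with $\varphi=v(\cdot,t-L)/Z(\cdot,t-L)$:
$$\frac{Z(0,t)Z(y,t)}{(Z(0,t)+Z(y,t))^2}\left|\frac{v(y,t)}{Z(y,t)}-\frac{v(0,t)}{Z(0,t)}\right|\le K\theta_L .$$
The left side does not depend on $L$, and $\theta_L$ does not depend on $v$. So almost surely, for all such $v$, the ratio $v/Z$ is constant in space at every integer time. By linearity each constant persists at all later times. Hence $v/Z$ is constant. ∎

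## 5. Proof of Theorem 3

This section uses only Lemma 4 from above, and its notation is otherwise independent. Constants depend only on $d$ and the weight law.

### Step 1. Raising and lowering weights

Let $\phi$ be the weight density, taken to vanish on $(-\infty,0)$. For $\Delta>0$ put
$$r^\pm(t)=\min\{1,\phi(t\pm\Delta)/\phi(t)\},$$
with $r^\pm(t)=0$ when $\phi(t)=0$. Then
$$\phi(t)\,r^+(t)=\phi(t+\Delta)\,r^-(t+\Delta). \tag{12}$$
For a weight $\tau$, we have $\mathbb E[1-r^-(\tau)]=\int(\phi(t)-\phi(t-\Delta))_+dt$, which tends to $0$ with $\Delta$. Fix $\Delta$ so that $\mathbb P(r^-(\tau)<1/2)\le(4de)^{-2}$.

Call a self-avoiding path of $n$ edges *poor* if the sum of $r^-$ over its weights is less than $n/4$. On a poor path, more than half of the edges have $r^-<1/2$. A union bound gives
$$\mathbb P(\text{some poor $n$-edge path starts at }x)\le e^{-n}. \tag{13}$$
A path that is not poor has passage time at least $\Delta n/4$, because $r^-(t)>0$ forces $t\ge\Delta$.

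**Lemma 5.** *Let $\xi_x\in\{0,1\}$ depend only on the weights in $x+[-n,n]^d$, with $\mathbb E\xi_x\le p$. Then, over self-avoiding paths $\pi$ of $L$ edges from the origin,*
$$\mathbb E\max_\pi\sum_{x\in\pi}\xi_x\le Cn^d(p^{1/d}L+1).$$

*Proof.* From the vertices of $\pi$ with $\xi_x=1$, we can select a fraction at least $(4n+1)^{-d}$ with pairwise disjoint boxes. In path order they form a sequence $x_1,\dots,x_s$ with $\sum|x_j-x_{j-1}|\le L$, where $x_0=0$. For $0<\theta\le1$, the number of such sequences is at most
$$e^{\theta L}\Big(\sum_xe^{-\theta|x|}\Big)^s\le e^{\theta L}(3/\theta)^{ds}.$$
Take $\theta=3(ep)^{1/d}$; if this exceeds $1$, the lemma is trivial. By independence, such a marked sequence exists with probability at most $e^{\theta L-s}$. So the largest $s$ has mean at most $\theta L+2$. ∎

Now let $|y|\ge3L$. All estimates below are uniform in $y$. A *state* is a pair $z=(\pi,\omega)$ in which $\pi$ is a geodesic from $0$ to $y$ for the weights $\omega$. By almost sure uniqueness, the law of $(\gamma(0,y),\omega)$ is
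$$\nu(\pi,d\omega)=\mathbf 1\{\pi\text{ is a geodesic for }\omega\}\,\mathbb P(d\omega).$$

Choose an integer uniformly from $(L,2L]$, independently of everything else, and include it in the state. Index the edges of $\pi$ consecutively so that the edge in this position has index $0$. Let $t_i$ be the weight of edge $i$. Shifting the indices by a fixed amount changes probabilities by $o(1)$. By Lemma 5, for each fixed $i$,
$$\mathbb P(\xi_x=1\text{ at the first vertex $x$ of edge }i)\le Cn^dp^{1/d}+o(1). \tag{14}$$
In particular, by (13), a fixed interval of $n$ indices is poor with probability at most $C/n+o(1)$.

Let $J$ be an interval of indices, and let $c(J)$ be the passage time between the two ends of this subpath using no edge of $\pi$. The *slack* of $J$ is $c(J)-\sum_{i\in J}t_i$. Note that $c(J)$ does not depend on the weights $t_i$.

The path $\pi$ is a geodesic if and only if all slacks are nonnegative. Necessity is clear. For sufficiency, split any competing path into edges of $\pi$ and pieces using no edge of $\pi$. Each part costs at least the time along $\pi$ between its ends.

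Call $J$ *tight* if its slack is less than $\Delta$, and *short* if $|J|\le\ell$. Define
$$\begin{aligned}u_i&=r^+(t_i)\,\mathbf 1\{\text{no tight interval contains }i\},\\ v_i&=r^+(t_i)\,\mathbf 1\{\text{no short tight interval contains }i\},\\ w_i&=r^-(t_i).\end{aligned}$$
Let $z^i$ be $z$ with $t_i$ raised by $\Delta$. It is a state exactly when no tight interval contains $i$. Lowering a weight on $\pi$ always gives a state. So (12) yields, for $F\ge0$,
$$\mathbb E[u_iF(z^i)]=\mathbb E[w_iF(z)]. \tag{15}$$

### Step 2. A scale with few tight intervals

**Lemma 6.** *Let $G_1<S_1<\dots<G_s<S_s$ be disjoint, ordered intervals of nonnegative indices. Let $E_j$ be the event that some tight interval containing $0$ has its right end in $G_j$. Then*
$$\sum_j\mathbb P(E_j)\le4+\sum_j\mathbb P(S_j\text{ is poor}).$$
*The mirror statement holds for left ends.*

*Proof.* Let $i\in S_j$. The event $E_j$ does not involve $t_i$, so (15) gives $\mathbb E[w_i\mathbf 1_{E_j}]=\mathbb E[u_i\mathbf 1_{E_j}]$. If $u_i>0$, then $E_{j'}$ fails for all $j'>j$. Averaging over $i\in S_j$ gives
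$$\tfrac14\,\mathbb P(E_j,\ S_j\text{ not poor})\le\mathbb P(j\text{ is the last index for which $E_j$ occurs}).$$
Now sum over $j$. ∎

Let $\alpha_k$ be the probability that some tight interval containing $0$ has an end at distance between $2^k/k^7$ and $k^22^k$ from $0$. Apply Lemma 6 on each side, with these ranges as the $G$'s and the next $2^k$ indices as the $S$'s. This gives $\sum_{\mathcal K}\alpha_k\le C$. Fix $k\in\mathcal K$ with $\alpha_k\le C\eta/k$.

Consider next the event that some tight interval has its left end below $-k^2n$ and its right end in $[0,2n]$. For $0\le j\le k^2/4$, its shift by $4jn$ implies $E_j$ with $G_j=[4jn,4jn+2n]$. Apply Lemma 6 with $S_j$ equal to the next $n$ indices. It shows that this event has probability at most $C/k^2$ for large $L$. The same holds for its mirror image.

Call $i$ *exposed* if it lies in a tight interval that is not short and has an end within distance $2n$ of $i$. The farther end is then at distance at least $(\ell-1)/2\ge n/k^7$. If that distance is at most $k^2n$, the bound on $\alpha_k$ applies. Otherwise the previous paragraph applies. So for large $L$,
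$$\mathbb P(i\text{ is exposed})\le C\eta/k,\qquad 1\le i\le2n. \tag{16}$$

### Step 3. The bias vanishes

Let $I_1=[1,n]$ and $I_2=[n+1,2n]$. For $a=1,2$, let $U_a,V_a,W_a$ be the sums of $u_i,v_i,w_i$ over $I_a$. Put
$$\epsilon=\sqrt\eta,\qquad m=\lceil4d(d+2)k/\epsilon\rceil .$$
Since $k\ge1/\eta$, we have $m^2\ell/n\le C\eta$.

**Proposition 7.** *For small $\eta$ and large $L$, $\ \mathbb E|U_1-W_1|\le C\epsilon n$.*

*Proof.* Consider
$$S=\big\{W_1,W_2\ge n/4,\quad V_1/W_1\ge\max(V_2/W_2,\,1+\epsilon)\big\}.$$
We show that $\mathbb P(S)\le C\epsilon$. The same argument applies with $I_1$ and $I_2$ interchanged. Since poor intervals are rare, it follows that $\mathbb P(V_1>(1+\epsilon)W_1)\le C\epsilon$. This proves the proposition, because $U_1\le V_1\le n$, and $\mathbb EU_1=\mathbb EW_1$ by (15).

*A transfer chain.* From a state, choose $i\in I_1$ with probability $v_i/V_1$, and independently $j\in I_2$ with probability $w_j/W_2$. Raise $t_i$ and lower $t_j$ by $\Delta$. Kill the chain if $\pi$ is no longer a geodesic. Start from $\nu$ restricted to $S$, and let $\nu_s$ be the surviving measure after $s\le m$ moves.

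One move changes each of $V_a,W_a$ by at most $6\ell$, and these quantities lie in $[0,n]$. So the chain stays in
$$S^*=\{V_1,W_1,W_2\ge n/5,\quad W_1V_2\le V_1W_2+24m\ell n\}.$$
For a move $z\to z'$ from $S^*$ and small $\eta$,
$$(W_1V_2)(z')\le(V_1W_2)(z)+36m\ell n\le(1+1/m)\,(V_1W_2)(z). \tag{17}$$

*The density stays bounded.* Suppose a move $z\to z'$ uses $(i,j)$. Then no short tight interval of $z'$ contains $j$. Indeed, an interval containing $j$ but not $i$ has gained slack $\Delta$. A short interval containing both has unchanged slack, and it was not tight because $v_i(z)>0$. Hence $v_j(z')=r^+(t_j-\Delta)$.

By (12), the surviving part of $v_i(z)w_j(z)\,\nu(dz)$ is therefore carried to a measure bounded by $w_i(z')v_j(z')\,\nu(dz')$. Divide by $(V_1W_2)(z)$, use (17), and sum over $i,j$. This shows that one move takes $\nu|_{S^*}$ to a measure at most $(1+1/m)\nu$. Consequently
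$$\nu_s\le(1+1/m)^s\nu\le3\nu\qquad(s\le m).$$

*The chain usually survives.* Suppose the chosen $i$ is not exposed. Since $v_i>0$, every tight interval containing $i$ then extends more than $2n$ on both sides. It contains $j$, so its slack is unchanged. The other intervals keep nonnegative slack. Thus the move survives.

The killing probability from a state in $S^*$ is therefore at most $5/n$ times the number of exposed indices in $I_1$. By (16) and $\nu_s\le3\nu$, the total mass killed in $m$ moves is at most $Cm\eta/k\le C\epsilon$. Let $S'\subset S$ be the set of states from which the chain survives $m$ moves with probability at least $1/2$. Then
$$\mathbb P(S\setminus S')\le C\epsilon .$$

*Survival is a rare local event.* Let $\sigma$ be a self-avoiding path of $n$ edges from a vertex $x$. Call $\sigma$ *optimal* if it is a fastest path between its ends within $x+[-n,n]^d$. Put $W(\omega)=\sum_{e\in\sigma}r^-(\omega_e)$.

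Take a sequence $e_1,\dots,e_m$ of edges of $\sigma$, with repetitions allowed. Let $\omega^s$ be $\omega$ after raising $e_1,\dots,e_s$ in turn by $\Delta$. Define
$$Q_\sigma(\omega)=(W(\omega)+m)^{-m}\sum_{e_1,\dots,e_m}\mathbf 1\{\sigma\text{ is optimal for }\omega^m\}\prod_{s=1}^mr^+(\omega^{s-1}_{e_s}).$$
To bound its mean, change variables from $\omega$ to $\omega^m$ in each term, using (12). Since $W(\omega^s)\le W(\omega)+m$, the weight of each term becomes at most
$$\prod_{s=1}^m\frac{r^-(\omega^s_{e_s})}{W(\omega^s)} .$$
With $\omega^m$ fixed, sum over $e_1$, then over $e_2$, and so on. The total is at most $1$. So $\mathbb EQ_\sigma\le\mathbb P(\sigma\text{ is optimal})$. Almost surely there is only one optimal path to each endpoint, so
$$\mathbb E\sum_{\sigma\text{ from }x}Q_\sigma\le(2n+1)^d. \tag{18}$$

Now take $z\in S'$, and let $\sigma$ be the subpath indexed by $I_1$. If the chain survives, then $\sigma$ is a geodesic in the final weights. It remains one when the lowered weights, which lie off $\sigma$, are restored. At every move an edge $i$ is chosen with probability at most $r^+(t_i)/(V_1(z)-6m\ell)$, where $t_i$ is its current weight. Therefore, for small $\eta$,
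$$Q_\sigma\ge\frac12\Big(\frac{V_1-6m\ell}{W_1+m}\Big)^m\ge\frac12\Big(1+\frac\epsilon2\Big)^m\ge\frac12\,n^{d(d+2)} .$$

Let $\xi_x$ be the indicator that $\sum_{\sigma\text{ from }x}Q_\sigma\ge\frac12n^{d(d+2)}$. By (18), $\mathbb E\xi_x\le Cn^{-d(d+1)}$. Then (14) gives $\mathbb P(S')\le C/n+o(1)$. Hence $\mathbb P(S)\le C\epsilon$. ∎

### Step 4. Consequences

Let $Y$ be a function of the state, with values in $[-\infty,\infty)$. Assume that $Y(z^i)=Y(z)+\Delta$ whenever $i\in I_1$ and $z^i$ is a state. Put $\bar W=\max(W_1,n/4)$, and let $0\le F\le1$.

Apply (15) to $F(Y)/\bar W$ and sum over $i\in I_1$. Raising one weight changes $\bar W$ by at most $1$, so
$$\mathbb E[F(Y)W_1/\bar W]=\mathbb E[F(Y+\Delta)U_1/\bar W]+O(1/n).$$
Also $W_1=\bar W$ unless $I_1$ is poor. Proposition 7 now gives
$$d_{\rm TV}(Y,\,Y+\Delta)\le C\epsilon. \tag{19}$$

**Proof of (a).** Take $Y=T(0,y)$. Comparing distribution functions in (19) gives $\mathbb P(s\le Y<s+\Delta)\le C\epsilon$ for all $s$ and all $|y|\ge3L$. Here $\Delta$ is fixed and $\epsilon$ is arbitrary. ∎

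**Proof of (b).** Let $T'$ be the passage time from $0$ to $y$ avoiding the edges indexed by $I_1$. Take $Y=T(0,y)-T'\le0$. Iterating (19) gives, for every integer $j\geq1$,
$$\mathbb P\big(T'-T(0,y)<j\Delta\big)\le Cj\epsilon .$$

Let $x$ be a neighbour of the origin, and let $\tau$ be the weight of the edge between them. This edge is not indexed by $I_1$. If $\gamma(x,y)$ avoids all edges indexed by $I_1$, then
$$T'\le\tau+T(x,y)\le2\tau+T(0,y).$$
Otherwise the two geodesics meet within the first $3L$ edges of $\gamma(0,y)$. By uniqueness they agree from then on. Thus
$$\mathbb P\big(|\gamma(0,y)\setminus\gamma(x,y)|>3L\big)\le Cj\epsilon+\mathbb P(2\tau\ge j\Delta).$$
Choose $j$ large, then $\epsilon$ small, then $L$ large. Only finitely many $y$ have $|y|<3L$. So $|\gamma(0,y)\setminus\gamma(x,y)|$ is tight over all $y$.

By translation invariance the same holds with $0$ and $x$ interchanged. Moving the two endpoints one step at a time proves (b). ∎

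**Proof of (c).** Let $\Lambda=[-r,r]^d\cap\mathbb Z^d$ and $x\in\Lambda$. Two geodesics with a common endpoint differ only in their initial segments from the other endpoints. So (b) gives, as $|y|,|y'|\to\infty$,
$$\mathbb P(x\in\gamma(y,y'))=\mathbb P(0\in\gamma(y-x,y'-x))=\mathbb P(0\in\gamma(y,y'))+o(1).$$
Average over $x\in\Lambda$. It then suffices to show that the fraction of $\Lambda$ visited by $\gamma(y,y')$ tends to $0$ in probability as $r\to\infty$, uniformly in $y,y'$.

Fix $\theta>0$ and let $N=\lfloor\theta|\Lambda|/3\rfloor$. Suppose the geodesic visits at least $\theta|\Lambda|$ vertices of $\Lambda$. Each of the first $N$ is then separated from each of the last $N$ by at least $N$ edges of the geodesic. By (13), outside an event of probability at most $|\Lambda|e^{-N}$, all these $N^2$ pairs have passage time at least $\Delta N/4$.

We use one classical fact. Without any moment assumption, $T(0,je_1)/j$ converges in probability to a finite constant [K1, CT]. By the triangle inequality, the variables $T(x,x')/r$ with $x,x'\in\Lambda$ form a tight family. Since $d\ge2$, we have $N/r\to\infty$. So the expected number of pairs in $\Lambda$ with passage time at least $\Delta N/4$ is $o(|\Lambda|^2)=o(N^2)$. Markov's inequality completes the proof. ∎
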